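# Positive curvature on homotopy spheres of odd order

Claude

*Autonomous unpublished manuscript*

## Introduction

Which smooth structures on a sphere carry positive curvature depends on the curvature one has in mind. Some exotic spheres fail to have positive scalar curvature [Hi], while all those that bound parallelizable manifolds have positive Ricci curvature, by a theorem of Wraith [Wr]. For sectional curvature, progress was long confined to dimension 7. Nonnegative curvature was found on one exotic 7-sphere by Gromoll and Meyer [GM], on ten by Grove and Ziller [GZ], and on all fourteen by Goette, Kerin and Shankar [GKS].

In 2026 He, Liu and Yau [HLY1] obtained positive curvature on every homotopy 7-sphere (see also [Ou]). Their method has since produced examples in dimensions 8, 9, 10, 11, 13 and 15 (cf. [GG1], [CDNZ], [HLY2], [DHZ], [CDN], [CDZ], [LLY]). The strongest result in high dimensions known to us is due to Galaz-García [GG2]. It gives a positively curved exotic sphere in each dimension $4k-1\ge 11$ with $64\nmid k$, and, by computer, in the remaining dimensions $4k-1<2^{16}$. It does not give a number of examples that is proved to grow with $k$.

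We prove that, away from the prime 2, Wraith's theorem holds for sectional curvature.

**Theorem A.** *Let $\Sigma$ be a homotopy sphere of dimension $m\geq 5$ which bounds a parallelizable manifold and has odd order in the Kervaire–Milnor group $\Theta_m$. Then $\Sigma$ admits a metric of positive sectional curvature.*

The spheres bounding parallelizable manifolds form a cyclic subgroup $bP_{m+1}\subset\Theta_m$, of order at most 2 unless $m=4k-1$. By [KM] and the known order of the image of $J$, the odd part of $|bP_{4k}|$ is
$$o_k=(2^{2k-1}-1)\cdot\operatorname{numerator}\big(|B_{2k}|/4k\big),$$
where $B_{2k}$ is the Bernoulli number. One has $o_k>(2k-1)!/\pi^{2k}$.

**Corollary B.** *In every dimension $4k-1\ge 7$, at least $(o_k-1)/2$ pairwise nondiffeomorphic exotic spheres admit positive sectional curvature. In particular, their number grows faster than any exponential function of $k$.*

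The statement one would like to have is the following.

**Conjecture.** *Every homotopy sphere of dimension at least 5 that bounds a parallelizable manifold admits positive sectional curvature.*

We do not prove this: our argument gives nothing new at the prime 2. What allows us to treat the other primes one at a time is a group of positively curved spheres. Let $g_0$ be the round metric on $S^{m-1}$. Let $\mathcal P_m\subset\Theta_m$ consist of the twisted spheres $D^m\cup_\phi D^m$, $\phi\in\mathrm{Diff}^+(S^{m-1})$, for which $\phi^*g_0$ is joined to $g_0$ by a path of positively curved metrics.

**Theorem C.** *For $m\ge5$, $\mathcal P_m$ is a subgroup of $\Theta_m$, and all its elements admit positive sectional curvature.*

**Theorem D.** *For $k\ge3$, $\mathcal P_{4k-1}$ contains every element of odd order of $bP_{4k}$.*

Theorem A follows from Theorems C and D, together with [HLY1] in dimension 7.

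The spheres of [DHZ], [CDZ] and [GG2] are obtained by regluing a sphere along the orbits of a linear semifree $S^3$ action. In each dimension their Eells–Kuiper invariants are multiples of a single rational number, whose odd prime factors are hard to control. Our main observation is that the action does not have to be global. It is enough to have it near an iterated 2-sphere bundle $Z\subset S^{4k-1}$, where it acts on a quaternionic summand of the normal bundle. The Pontryagin numbers of that summand then become free parameters, and there are enough of them to reach every odd prime.

In Section 1 we show how to trade parameters for dimensions in a family of positively curved spheres, and deduce Theorem C. The regluing along $Z$ is carried out in Section 2, and the resulting spheres are identified in Section 3. Theorem D is proved in Section 4, and Section 5 discusses what is left open. Throughout, curvature means sectional curvature, and products of bundles are fiber products over their common base.

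## 1. Families of positively curved spheres

A *positive family* over a manifold $O$ is a smooth bundle with closed fibers, carrying a smoothly varying metric of positive curvature on each fiber. It is *modelled on* a Euclidean vector bundle $V\to O$ if, outside a compact subset of $O$, it is identified with the bundle $S(V)$ of round unit spheres.

We begin with an estimate for thin fibers. Let $N\to B$ be a bundle with closed fibers over a compact manifold, possibly with boundary. Fix a horizontal distribution, fiber metrics $g_F$ of curvature $\ge\kappa>0$, and a positively curved metric $g_B$ (any metric if $\dim B=1$). For a positive function $f$ on $B$ set
$$g_\varepsilon=g_B+\varepsilon^2f^2g_F .$$
Horizontal transport along the geodesic with initial velocity $X\in TB$ turns the metrics $g_F$ into a curve of metrics on one fiber. Denote its first two derivatives by $\dot g_X,\ddot g_X$, and put
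$$\omega(X)=\max_{\text{fiber}}\Big(|\dot g_X|^2+|\nabla\dot g_X|^2+|\ddot g_X|+|d\log f(X)|\,|\dot g_X|\Big),$$
where norms and $\nabla$ refer to $g_F$. For principal connections $\omega=0$, and that case of the next lemma is essentially the connection estimate of [CDZ].

**Lemma 1.1.** *There are $C_1,\varepsilon_0>0$ such that $g_\varepsilon$ has positive curvature whenever $\varepsilon<\varepsilon_0$ and*
$$(1.2)\qquad -\operatorname{Hess}f(X,X)/f\ \ge\ (1+3/\kappa)\,\omega(X)+C_1\varepsilon^2|X|^2\quad\text{for all }X.$$
*The constants depend on $f$ only through a bound on the $C^2$ norm of $\log f$, and are uniform in compact families of the other data.*

*Proof.* Let $X,Y,X'$ be horizontal and $v,w,v'$ vertical, with lengths measured in $g_\varepsilon$. The O'Neill tensor $A$ is $O(\varepsilon)$, and the second fundamental form of the fibers is $O(1)$. For basic $X,Y$, neither the vertical field $A_XY$ nor its covariant differential along a fiber depends on $\varepsilon$. Hence the formulas of [ON] give, on unit vectors,
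$$R(X,Y,Y,X)=R_B(X,Y,Y,X)+O(\varepsilon^2),\qquad R(X,Y,X',v)=O(\varepsilon),$$
and all components with two horizontal and two vertical entries are $O(1)$. The Gauss and Codazzi equations give, on unit vectors with $v\perp w$,
$$R(v,w,w,v)\ge\frac{\kappa}{\varepsilon^2f^2}-O(1),\qquad |R(v,w,v',X)|\le\frac{\sqrt{\omega(X)}}{\varepsilon f}+O(\varepsilon).$$
Finally, put $\gamma=\varepsilon^2f^2g_F$. The Jacobi equation for holonomy fields yields
$$R(X,v,v,X)=|A_Xv|^2+\big(\tfrac14\dot\gamma\gamma^{-1}\dot\gamma-\tfrac12\ddot\gamma\big)(v,v)\ \ge\ H(X)|v|^2,$$
where $H(X)=-\operatorname{Hess}f(X,X)/f-\omega(X)$.

Every plane has an orthonormal basis $X+v$, $Y+w$ with $X\perp Y$ and $v\perp w$, obtained by diagonalizing the horizontal part of the metric. Put $\alpha_0=|X||Y|$, $\alpha_1^2=|X|^2|w|^2+|Y|^2|v|^2$ and $\alpha_2=|v||w|$, so that $\sum\alpha_j^2=1$. If $\kappa_B>0$ bounds the curvature of $B$ from below, the curvature of the plane is at least
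$$\begin{aligned}&(\kappa_B-O(\varepsilon^2))\alpha_0^2+\Big(\frac\kappa{\varepsilon^2f^2}-O(1)\Big)\alpha_2^2+H(X)|w|^2+H(Y)|v|^2\\&\quad-O(1)\alpha_0\alpha_2-O(\varepsilon)(\alpha_0+\alpha_2)\alpha_1-\frac{2\alpha_2}{\varepsilon f}\Big(\sqrt{\omega(X)}\,|w|+\sqrt{\omega(Y)}\,|v|\Big).\end{aligned}$$
The last term is bounded in absolute value by
$$\frac{2\kappa}{3\varepsilon^2f^2}\alpha_2^2+\frac3\kappa\big(\omega(X)|w|^2+\omega(Y)|v|^2\big).$$
The two terms before it are bounded by $\frac12\kappa_B\alpha_0^2+O(1)\alpha_2^2+O(\varepsilon^2)\alpha_1^2$. Thus (1.2) gives positivity for $C_1$ large and $\varepsilon$ small. $\square$

Let $\xi,V$ be Euclidean vector bundles over $O$, with $\operatorname{rank}V\ge3$. Radial projection identifies $\xi\times S(V)$ with the open set $S(\xi\oplus V)\setminus S(\xi)$.

**Proposition 1.3.** *Let $\mathcal F$ be a positive family over the total space of $\xi$, modelled on the pullback of $V$. Replace $\xi\times S(V)\subset S(\xi\oplus V)$ by $\mathcal F$. Then the resulting bundle over $O$ can be made a positive family modelled on $\xi\oplus V$.*

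*Proof.* Choose horizontal distributions for the bundles $\mathcal F|_{\xi_o}\to\xi_o$, smoothly in $o\in O$. Arrange that they and the fiber metrics are the standard ones outside a compact set $K\subset\xi$. All constants below are uniform for $o$ in a compact neighborhood $K'$ of the projection of $K$.

On the open unit ball of $\xi_o$, with its flat metric, let $f=\sqrt{1-|x|^2}$. Then
$$Q(X):=-\operatorname{Hess}f(X,X)/f=|X|^2/f^2+\langle x,X\rangle^2/f^4,\qquad |d\log f(X)|^2\le Q(X).$$
For $0<\delta\le1$ the map $\rho(x)=\delta\,(1-\log(1-|x|^2))\,x$ is a diffeomorphism of the ball onto $\xi_o$. Differentiating, and using that $f\log f$ is bounded, we get
$$|d\rho(X)|\le C\delta\sqrt{Q(X)},\qquad |d^2\rho(X,X)|\le C\delta\,Q(X).$$
Since $\mathcal F$ is standard off $K$, the family $\rho^*\mathcal F$ satisfies $\omega\le C'\delta Q$, with $C'$ independent of $\delta$. Fix $\delta$ so that $(1+3/\kappa)\omega\le Q/4$. Then fix a closed concentric ball $B$ of radius less than 1 whose interior contains $\rho^{-1}(K)$.

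The metrics $g_\eta=dx^2+\eta^2df^2$ are those of half ellipsoids. They are positively curved, and converge smoothly on $B$ to the flat metric as $\eta\to0$. We can therefore fix $\eta$ so that, with respect to $g_\eta$,
$$-\operatorname{Hess}f(X,X)/f\ge(1+3/\kappa)\omega(X)+|X|^2/2\quad\text{on }B.$$
By Lemma 1.1, $g_\eta+\varepsilon^2f^2g_F$ has positive curvature over $B$ for all small $\varepsilon$.

To close up, write the metric of the ellipsoid $\{|x|^2+|y|^2/\eta^2=1\}\subset\xi_o\oplus V_o$ as
$$dt^2+h(t)^2g_{S(\xi_o)}+F(t)^2g_{S(V_o)},\qquad 0\le t\le L,\quad h=|x|,\quad F=\eta f.$$
The eigenvalues of its curvature operator are among
$$-h''/h,\quad (1-h'^2)/h^2,\quad -F''/F,\quad (1-F'^2)/F^2,\quad -h'F'/(hF).$$
They remain positive if $F$ is replaced by any function which is positive on $[0,L)$, even at $0$, odd at $L$ with slope $-1$, and has $-F''/F>0$ on $[0,L]$. These functions form a convex set.

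Let $B$ correspond to $t\le t_1$. By strict concavity of $f(t)$, for small $\varepsilon$ we have
$$\varepsilon f'(t_1)>-\varepsilon f(t_1)/(L-t_1)>-1.$$
Hence the convex set contains a function $F_\varepsilon$ equal to $\varepsilon f$ on $[0,t_1]$. It extends our metric to the whole fiber over $o$. Here we identify the ellipsoid with $S(\xi_o\oplus V_o)$ by an $\mathrm O(\xi_o)\times\mathrm O(V_o)$ equivariant diffeomorphism that is given by $\rho$ over $B$.

When $o$ is not in the projection of $K$, the result is one fixed invariant metric on $S(\xi_o\oplus V_o)$. It is joined to the round metric through invariant metrics of positive curvature: move $F_\varepsilon$ linearly to $\eta f$, let $\eta$ go to 1, and undo the reparametrization of the orbit interval. Running through this path by means of a cutoff function on $O$ makes the family round outside $K'$. $\square$

*Proof of Theorem C.* If $\phi^*g_0$ and $\psi^*g_0$ lie in the path component of $g_0$, so do $\psi^*\phi^*g_0$ and $(\phi^{-1})^*g_0$. Since $\phi\mapsto D^m\cup_\phi D^m$ is a homomorphism, $\mathcal P_m$ is a subgroup. A path from $g_0$ to $\phi^*g_0$ is the same thing as a positive family over $\mathbb R$, modelled on $\mathbb R^m$, whose identifications at the two ends differ by $\phi$. Now apply Proposition 1.3 with $O$ a point and $\xi=\mathbb R$. $\square$

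## 2. Twisting along towers of 2-spheres

Let $G=S^3$ be the group of unit quaternions. Let $U$ be a quaternionic vector bundle of rank $n\ge2$, and $\xi$ a Hermitian line bundle, over a closed connected manifold $Z$. We write points of
$$T=(\xi\oplus\mathbb R)\oplus U$$
as $(s,y)$, and let $G$ act by right multiplication on $y$. A *twist* is a smooth map $\beta\colon(\xi\oplus\mathbb R)\times S(U)\to G$, equal to 1 outside a compact set, with
$$\beta(s,yg)=g^{-1}\beta(s,y)g .$$
Thus $\phi_\beta(s,y)=(s,y\beta(s,y))$ is a family of gauge transformations of Hopf bundles. If $T$ is an open subset of a manifold $N$, we write $N[\beta]$ for the result of cutting along $\{|y|=1\}$ and regluing by $\phi_\beta$. This changes $N$ only in a compact part of $T$.

We use the star bundle description of Sperança [Sp], modelled on [GM]. Let $P\to T$ be the principal $G$ bundle obtained from the trivial bundles over $\{|y|\le1\}$ and $\{|y|\ge1\}$ by identifying $(s,y,g)$ with $(s,y,\beta(s,y)g)$. The formula
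$$(s,y,g)\star\gamma=(s,y\gamma,\gamma^{-1}g)$$
defines a second free action on $P$, commuting with the principal action. Its quotient map is $\pi\colon P\to T[\beta]$, $\pi(s,y,g)=(s,yg)$.

The next result is a version with parameters of the construction of He, Liu and Yau [HLY1] (see also [DHZ], [CDZ]). The mechanism is theirs: a concave fiber radius over one disk, and a thin second disk. We give a proof because we need the metrics to return to the round one where the twist is absent.

**Proposition 2.1.** *The bundle $D(U)\cup_{\phi_\beta}D(U)$ over the total space of $\xi\oplus\mathbb R$ can be made a positive family modelled on $U\oplus\mathbb R$.*

*Proof.* For each $s$, extend $P$ to the one point compactification $M$ of the fiber of $U$. We give $M$ a metric $dt^2+h(t)^2g_{S(U)}$, $0\le t\le L$, with $h=\sin t$ on $[0,\pi/2]$, and place the cut at $t=1/2$. By averaging, choose a $\star$-invariant principal connection $\vartheta$, smoothly in $s$. Arrange that it is the product connection for $t\ge3/4$, and also for all $s$ outside a compact set $K$. Give $P$ the $\star$-invariant metric $g_M+r^2|\vartheta|^2$, where
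$$r=\varepsilon\,(1-C_2\varepsilon^2\psi(t)),\qquad \psi=1-\cos t\ \text{ on }[0,1].$$
By O'Neill's formula it suffices to make the $\pi$-horizontal planes positively curved.

On the cap $\{t\le1\}$ we have $\operatorname{Hess}\psi\ge\frac12g_M$. Let $C_1$ be a constant that works in Lemma 1.1, over this cap, for all the functions $f=1-c\psi$ with $0\le c\le1$. Fix $C_2=\max(2C_1,1)$. Then $P$ has positive curvature over the cap for all small $\varepsilon$.

Where $\vartheta$ is the product connection, $P$ is a warped product. Let $X^\perp$ be the component of $X\in TM$ orthogonal to $\partial_t$. A $\pi$-horizontal vector has the form $X+v$, where $v$ is the image of $X^\perp$ under a linear map of norm at most $h/r$. For two such vectors $X+v$, $Y+w$ put
$$\alpha=|dt(X)Y^\perp-dt(Y)X^\perp|,\qquad \alpha'=|X^\perp\wedge Y^\perp|.$$
Their unnormalized curvature is
$$-\frac{h''}h\alpha^2+\frac{1-h'^2}{h^2}\alpha'^2+\frac{1-r'^2}{r^2}|v\wedge w|^2-\frac{r''}r|dt(X)w-dt(Y)v|^2-\frac{r'h'}{rh}|X^\perp\otimes w-Y^\perp\otimes v|^2 .$$
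The last two squared norms are at most $(h/r)^2\alpha^2$ and $2(h/r)^2\alpha'^2$. For small $\varepsilon$ we have $|r'|\le1$ and $(\varepsilon/r)^3\le2$. Hence the curvature is positive provided that
$$(2.2)\qquad 2C_2h^2(\psi'')_-<-h''/h,\qquad 4C_2h(\psi'h')_-<(1-h'^2)/h^2$$
on $[0,L]$, where $(\cdot)_-$ is the negative part.

Put $c=1/(10C_2)$. Taking $L$ large, continue $h$ with $h''<0$ so that $|h'|\le c$ from $\pi/2$ up to a final interval, on which $h=c\sin((L-t)/c)$. Continue $\psi$ with $\psi''\ge0$ and $0\le\psi'\le1$. Then (2.2) holds, since the left side of the second inequality is at most $4C_2c=2/5$. To make $\psi$ smooth on $M$, cut off $\psi'$ within distance $\delta$ of $L$, with $|\psi''|\le2/\delta$. Since $h\le\delta$ there, (2.2) survives for small $\delta$. Finally choose $\varepsilon$.

For $s\notin K$ the quotient is one fixed $\mathrm{Sp}(n)$ invariant metric on $M$. We join it to the round metric through invariant metrics of positive curvature. First scale $\psi$ to 0, which preserves (2.2). Then let the constant $r^{-2}$ decrease to 0, which undoes a Cheeger deformation of $g_M$. Last, deform $g_M$ to the round metric among rotationally symmetric metrics. A cutoff function in $s$ finishes the proof, as in Proposition 1.3. $\square$

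We now specify $Z$. Let $Z_0$ be a point, and let $Z_l=S(\xi_l\oplus\mathbb R)$ for a Hermitian line bundle $\xi_l$ over $Z_{l-1}$. A *tower of type $(n,i)$*, where $n\ge\max(i,2)$, consists of

* such a manifold $Z=Z_{2i}$, of dimension $4i$;
* one further line bundle $\xi=\xi_{2i+1}$ over $Z$;
* a quaternionic bundle $U$ of rank $n$ over $Z$ such that the real bundle $U\oplus\xi_1\oplus\dots\oplus\xi_{2i+1}$ is stably trivial.

In particular $TZ\oplus\xi\oplus U$ is stably trivial. We always put $k=n+i+1$, so that $\dim T=4k-1$.

**Theorem 2.3.** *For every tower there is an open embedding $T\subset S^{4k-1}$ such that $S^{4k-1}[\beta]\in\mathcal P_{4k-1}$ for every twist $\beta$.*

*Proof.* Let $V_0=\mathbb R^{4k-1}$. For $l=1,\dots,2i+1$, pull $V_{l-1}$ back to $Z_{l-1}$ and split it as $\xi_l\oplus V_l$. This is possible because $\operatorname{rank}V_l\ge4n+1>\dim Z$. For the same reason the stably isomorphic bundles $V_{2i+1}$ and $U\oplus\mathbb R$ are isomorphic.

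Let $O_0=\mathbb R$, and let $O_l$ be the total space of $\xi_l\oplus\mathbb R\to Z_{l-1}$. Then $O_l$ is also the total space of $\xi_l$ over $Z_{l-1}\times\mathbb R$. Moreover $Z_{l-1}\times\mathbb R$ is open in $O_{l-1}$: it is the complement of the zero section if $l\geq2$, and all of $O_0$ if $l=1$. We obtain open embeddings
$$O_l\times S(V_l)\ \subset\ (Z_{l-1}\times\mathbb R)\times S(\xi_l\oplus V_l)\ \subset\ O_{l-1}\times S(V_{l-1}).$$
Together with stereographic projection they give
$$T\subset O_{2i+1}\times S(U\oplus\mathbb R)\subset\dots\subset\mathbb R\times S^{4k-2}\subset S^{4k-1}.$$

We claim that $(O_l\times S(V_l))[\beta]\to O_l$ is a positive family modelled on $V_l$. For $l=2i+1$ this is Proposition 2.1. If it holds for $l$, Proposition 1.3 gives a positive family over $Z_{l-1}\times\mathbb R$ modelled on $V_{l-1}$, which extends over $O_{l-1}$ by round spheres. This proves the claim by descending induction. For $l=0$, since $\phi_\beta$ preserves orientation, it says that $S^{4k-1}[\beta]\in\mathcal P_{4k-1}$. $\square$

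## 3. Topology of the twisted spheres

Fix a tower and a twist $\beta$, and let $\Sigma=S^{4k-1}[\beta]$. The *degree* $d$ of $\beta$ is the degree of $\beta(\cdot,y)\colon\mathbb R^3\cup\{\infty\}\to G$. We call $\beta$ *extendable* if it is the restriction of a twist $\tilde\beta$ for $U\oplus\mathbb H^2$.

**Proposition 3.1.** *If $\beta$ is extendable, then $\Sigma\in bP_{4k}$.*

*Proof.* Let $\chi\geq0$ be a smooth function on $[0,1]$, equal to 1 near 0 and to 0 near 1. Define $\theta\colon P\times S(\mathbb H^2)\to G$ by
$$\theta(s,y,g,w)=\tilde\beta\Big(s,\frac{(y,\chi(|y|)w)}{|(y,\chi(|y|)w)|}\Big)\,g\ \text{ for }|y|\le1,\qquad\theta(s,y,g,w)=g\ \text{ for }|y|\ge1 .$$
The two formulas agree under the clutching. The map $\theta$ is equivariant for the principal action, and it equals $g$ outside a compact part of $T$. It also satisfies $\theta(b\star\gamma,w\gamma)=\gamma^{-1}\theta(b,w)$ for $b\in P$.

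For fixed $w_0$, the map $f_0=\theta(\cdot,w_0)$ trivializes $P\to T$. So $f_0^{-1}(1)\cong T$.

The fibers of $T[\beta]\to Z$ are punctured twisted spheres, hence contractible. The principal bundle $\pi\colon P\to T[\beta]$ is trivial over the zero section, and is therefore trivial. Thus there is a $\star$-equivariant map $w\colon P\to S(\mathbb H)\subset S(\mathbb H^2)$. The map $f_1(b)=\theta(b,w(b))$ trivializes $\pi$, so $f_1^{-1}(1)\cong T[\beta]$.

Since $S(\mathbb H)$ is contractible in $S(\mathbb H^2)$, the maps $f_0$ and $f_1$ are joined by a homotopy that is constant outside a compact set. Make it transverse to 1. The preimage $N\subset P\times[0,1]$ of 1 is a cobordism from $T$ to $T[\beta]$, and is a product outside a compact set.

The normal bundle of $N$ and the vertical bundle of $P\to T$ are both trivialized by the Lie algebra of $G$. So $TN$ is stably the pullback of the tangent bundle of $T$. This isomorphism is the obvious one on $f_0^{-1}(1)$ and on the product part. Extend $N$ as a product over the rest of $S^{4k-1}$, and pull back the standard stable framing of $S^{4k-1}$. We obtain a framed cobordism from the standard framed sphere to $\Sigma$, and capping it with $D^{4k}$ proves the claim. $\square$

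Let $p$ be a prime dividing $o_k$. The signature of a parallelizable filling, taken modulo $p$, defines a surjective homomorphism $\operatorname{sgn}_p\colon bP_{4k}\to\mathbb Z/p$ by [KM]. To express $\operatorname{sgn}_p(\Sigma)$ we need some notation. Put $\tau=\tanh^2x$, $a=\tau^{-1}$, and
$$\lambda(\tau)=\frac{\tanh2x}{2x}=\Big((1+\tau)\sum_{j\ge0}\frac{\tau^j}{2j+1}\Big)^{-1}=1-\tfrac43\tau+\tfrac{56}{45}\tau^2-\tfrac{244}{189}\tau^3+\tfrac{17872}{14175}\tau^4-\cdots.$$
For a Laurent polynomial $\Psi(\tau)$, let $\Lambda(\Psi)$ be the coefficient of $\tau^1$ in $\Psi\lambda$. Define Laurent polynomials $\varphi_r(\tau)$ by
$$(3.2)\qquad\frac\sigma{y^2}\cdot\frac{1-\tau\sigma}{1-a\sigma}=\exp\sum_{r\ge1}\varphi_r\,y^{2r},\qquad\sigma=\tanh^2y .$$
Let $\pm y_1,\dots,\pm y_n$ be the Chern roots of $U$, and let $s_r=\sum_jy_j^{2r}$. To the tower we attach
$$(3.3)\qquad\Phi=a^n\int_Z\exp\sum_r\varphi_rs_r .$$

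**Proposition 3.4.** *If $\beta$ is extendable of degree $d$ and $p\mid o_k$, then $d\Lambda(\Phi)\in\mathbb Z_{(p)}$ and*
$$\operatorname{sgn}_p(\Sigma)\equiv\pm d\,\Lambda(\Phi)\pmod p .$$

When $Z$ is a point, the filling used below is that of [DHZ], [CDZ] and [GG2], and the series $\lambda$ appears in [GG2, Theorem C].

*Proof. Step 1: a filling of signature zero.* Let $\zeta=\xi\oplus\mathbb R^2$, and regard $S(\zeta)$ as the fiberwise compactification of $\xi\oplus\mathbb R$. Let $Y=\mathbb HP(U)\subset X=\mathbb HP(U\oplus\mathbb H)$, with tautological bundle $E_0$. Thus $X=D(U)\cup D(E_0|_Y)$. Set
$$W_0=\big(D(\zeta)\times X\big)\ \cup\ \big(D(\zeta)\times D(E_0|_Y)\big),$$
glued along $S(\zeta)\times D(E_0|_Y)$ by $\phi_\beta$. Its boundary is $S(\zeta)\times D(U)\cup_{\phi_\beta}D(\zeta)\times S(U)$. This is the double of a large disk bundle $D(T)$, twisted by $\beta$ in one half. Attach the other half to $D(T)\subset\partial D^{4k}$. The result $W=W_0\cup D^{4k}$ has boundary $\Sigma$.

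The interior of $W_0$ contains two closed submanifolds meeting in $Y$. One is $X$, with normal bundle $\zeta$. The other is $Y_+=S(\zeta\oplus\mathbb R)\times Y$, whose normal bundle $E$ is obtained from $E_0$ by clutching with $\beta$. We have $W_0\simeq X\cup_YY_+$. So $H^*(W_0)$ is torsion free, lies in even degrees, and injects into $H^*(X)\oplus H^*(Y_+)$. In particular $\operatorname{ch}$ is injective on $K(W_0)$.

Extend $E_0$ over $Y_+$ by pullback, and $E$ over $X$ by $E_0$. Then $E$ has a transverse section with zero set $Y_+$. So $e=-c_2(E)$ lifts to $H^4(W_0,\partial W_0)$, where it is, up to sign, the Thom class of $Y_+$. Let $z\in H^4(W_0,\partial W_0)$ be the Thom class of $X$. Since $\zeta$ has a trivial summand, $z^2=0$. For the appropriate orientation of $\zeta$, the relative class
$$u=e-dz$$
lifts $-c_2(E_0)$, as one sees on $X$ and $Y_+$.

Since $Z$ is a retract of $W_0$, the group $\tilde H^*(W)=H^*(W_0,D(T))$ is the kernel of $H^*(W_0)\to H^*(Z)$, and likewise in $K$-theory. This kernel is the free $H^*(Z)$ module on the classes $e^r$ and $ze^{r-1}$, $1\le r\le n$. In the middle degree the multiples of $z$ form an isotropic subspace of half the dimension. Hence $\operatorname{sign}W=0$.

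*Step 2: the tangent bundle.* We have stably $TZ+\xi=-U$, and the tangent bundle along the fibers of $Y\to Z$ is $\operatorname{Hom}_{\mathbb H}(E_0,U)-\operatorname{End}_{\mathbb H}(E_0)$. Regard $U,E_0,E$ as complex bundles. Checking on $X$ and $Y_+$, we find
$$TW_0\otimes\mathbb C-4k=(U-E_0-2)(E_0-2)+2(E-2)\quad\text{in }K(W_0).$$

We lift this class to $K(W_0,\partial W_0)$. The section of $E$ gives a lift $\hat E$ of $E-2$ with $\operatorname{ch}\hat E=2\cosh\sqrt e-2$. Since $\beta$ extends to $U\oplus\mathbb H$, we can also clutch $E_0$ over $S(\zeta\oplus\mathbb R)\times X$. Subtracting $E_0$ gives a class on the Thom space of $\zeta\to X$, and hence in $K(W_0,\partial W_0)$. Its Chern character is $2\cosh\sqrt{u+dz}-2\cosh\sqrt u$. Subtracting this class from $\hat E$ gives a lift $\hat E_0$ of $E_0-2$ with $\operatorname{ch}\hat E_0=2\cosh\sqrt u-2$. Put
$$\Xi=(U-E_0-2)\hat E_0+2\hat E .$$
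Its pullback to $K(W,\partial W)$ lifts $TW\otimes\mathbb C-4k$.

*Step 3: the $L$-number.* The $L$-class of a real bundle is a universal polynomial in the Chern character of its complexification, so $L(\Xi)$ is defined. With $u=x^2$ and $\ell(x)=x\coth x$, Step 2 gives
$$L(\Xi)=\frac{\ell(\sqrt e)^2}{\ell(2x)}\prod_j\frac{\ell(x+y_j)\,\ell(x-y_j)}{\ell(y_j)^2}.$$
Write its component $F$ of degree $4k$ as a polynomial in $e$ and $z$ over $H^*(Z;\mathbb Q)$. Since $z^2=0$ and $\dim Z<4k-4$, it is divisible by $e$. Therefore
$$\int_WF=\pm\int_{Y_+}F/e=\pm d\int_Y\partial_e\big(F(u,e)/e\big)\big|_{e=u}.$$

Integration along the fibers of $Y\to Z$ is given, up to sign, by $\operatorname{Res}_{u=0}(\,\cdot\,)\,du/\prod_j(u-y_j^2)$, expanded in the nilpotent classes $y_j^2$. For degree reasons we may then replace $F$ by all of $L(\Xi)$. Now use
$$\partial_u\big(\ell(x)^2/u\big)\,du=-\frac{d\tau}{\tau^2},\qquad\coth(x+y)\coth(x-y)=a\,\frac{1-\tau\sigma}{1-a\sigma}.$$
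By (3.2) and (3.3),
$$\int_WL(\Xi)=\pm d\operatorname{Res}_{\tau=0}\Phi\,\lambda\,\frac{d\tau}{\tau^2}=\pm d\,\Lambda(\Phi).$$

*Step 4: the signature theorem.* Let $W'$ be a parallelizable filling of $\Sigma$, and let $N=W\cup_\Sigma-W'$. The class $TN\otimes\mathbb C-4k-\Xi$ vanishes on $W$ and on $W'$, so it comes from $K^{-1}(\Sigma)=\tilde K(S^{4k})$. Its Chern character is thus an integer $r$ times the orientation class. The coefficient of $y^{2k}$ in $\log\ell(y)$ is $2^{2k}(2^{2k-1}-1)B_{2k}/(k\,(2k)!)$. Hirzebruch's theorem now gives
$$-\operatorname{sign}W'=\pm d\,\Lambda(\Phi)+r\cdot2^{2k-1}(2^{2k-1}-1)B_{2k}/k .$$

If $p-1$ divided $2k$, then $p$ would divide the denominator of $B_{2k}$ and would not divide $2^{2k-1}-1$, contrary to $p\mid o_k$. So $p-1\nmid2k$, and in this case $B_{2k}/k$ is classically known to lie in $\mathbb Z_{(p)}$. Since $p\mid o_k$, the last term lies in $p\mathbb Z_{(p)}$. $\square$

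## 4. Spheres of odd order

It remains to find twists whose degree has the right power of $p$, and enough towers. For the twists we use the exponent theorem of Selick [Se], in the form given by Cohen, Moore and Neisendorfer [CMN]: *for a prime $p\ge5$, the $p$-th power map of $\Omega^2S^3_{(p)}$ factors up to homotopy through $S^1_{(p)}$.* Looping once, the $p$-th power map is null-homotopic on each component of $\Omega^3S^3_{(p)}$. We also use Serre's theorem that $\pi_j(S^3)$ is finite of order prime to $p$ for $3<j<2p$.

**Lemma 4.1.** *Let $p\ge5$ be a prime and $q=\lfloor2k/(p-1)\rfloor$. Every tower with $2i<p-1$ has an extendable twist whose degree is $p^q$ times an integer prime to $p$.*

*Proof.* The manifold $X'=\mathbb HP(U\oplus\mathbb H^2)$ has dimension $4k$. Let $\mathcal G\to X'$ be the bundle of groups associated with the Hopf bundle by conjugation. Up to homotopy, a twist for $U\oplus\mathbb H^2$ is a fiberwise pointed map $S(\zeta)\to\mathcal G$ over $X'$. We construct it as a composition $S(\zeta)\to S^3\to\mathcal G$.

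The first map amounts to a map from the Thom space of $\xi\oplus\mathbb R\to Z$ to $S^3$. This space is a suspension of dimension $4i+3<2p$. The obstructions to extending the identity of its bottom cell are therefore additive and of order prime to $p$. So the first map exists with degree prime to $p$.

The second map is a section of the fiberwise loop space $\Omega^3\mathcal G$. Homotopy classes of sections form an abelian group. By induction on the cells of $X'$, its localization at $p$ is the corresponding group for the fiberwise localization $\mathcal G_{(p)}$. It thus suffices to find a section of $\Omega^3\mathcal G_{(p)}$ of degree $p^q$.

The pointed fibration $\mathcal G_{(p)}$ is classified by a map $X'\to\mathcal B$, where $\mathcal B$ is the classifying space of the pointed self-equivalences of $S^3_{(p)}$ of degree one. This space is simply connected, with $\pi_j\mathcal B=\pi_{j+2}(S^3)_{(p)}$ for $j\ge2$. So it is $(2p-3)$-connected. Since $\dim X'<(2p-2)(q+1)$, the diagonal map $X'\to\mathcal B^{q+1}$ deforms into the subspace where some coordinate is the base point. Hence, after subdivision, $X'$ is a union of subcomplexes $A_0,\dots,A_q$ over each of which $\mathcal G_{(p)}$ is trivial.

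Over $A_0$ there is a section of degree 1. Suppose we have a section of degree $p^{l-1}$ over $A_0\cup\dots\cup A_{l-1}$. On the intersection with $A_l$ it is a map into one component of $\Omega^3S^3_{(p)}$. Its $p$-th power is null-homotopic there, and so extends over $A_l$. After $q$ steps we are done. $\square$

**Lemma 4.2.** *Let $p>2i$ be an odd prime and $n\ge\max(i,2)$. Every product $a^n\varphi_{j_1}\cdots\varphi_{j_m}$ with $j_1+\dots+j_m=i$ is a $\mathbb Z_{(p)}$-linear combination of the polynomials $\Phi$ of towers of type $(n,i)$.*

*Proof.* For $i=0$ take $Z$ to be a point. Otherwise, let $I=(r_1\le\dots\le r_m)$ be a partition of $i$, and put $l_c=2(r_1+\dots+r_c)$ and $l_0=0$. Fix $N$ with $2^N>2i$. We define a tower $Z_I$ inductively. Let $h_l\in H^2(Z_l)$ be the Thom class of $\xi_l$. For $c=1,\dots,m$, give $\xi_{l_c+1}$ the first Chern class
$$t_c=2^N\sum_{l_{c-1}<l\le l_c}h_l ,$$
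and let all other $\xi_l$ be trivial.

For a line bundle $\eta$ over $Z_I$ we have $\eta^{2^N}-1\equiv(\eta-1)^{2^N}=0$ modulo $2K(Z_I)$. So $\bigoplus\xi_l$ has a stable inverse of the form $\kappa\oplus\kappa$ with $\kappa$ complex. As a real bundle this is $\kappa\otimes_{\mathbb C}\mathbb H$. Since $\dim Z_I\le4n$, it is stably isomorphic to a quaternionic bundle $U$ of rank $n$. This completes the tower, and $s_r=-\frac12\sum_ct_c^{2r}$.

By (3.3), it suffices to show that the matrix of numbers $\int_{Z_I}s_{j_1}s_{j_2}\cdots$, indexed by partitions $I,J$ of $i$, is invertible over $\mathbb Z_{(p)}$. As $2\,i!$ is a unit, we may replace the products of the $s_r$ by the monomial symmetric functions $m_J(t_1^2,\dots,t_m^2)$.

If $J$ has more than $m$ parts, then $m_J=0$. Suppose it has exactly $m$ parts. Since $t_1,\dots,t_c$ come from $Z_{l_c}$, a monomial $\prod t_c^{2j_c}$ vanishes unless $j_1+\dots+j_c\le r_1+\dots+r_c$ for all $c$. These inequalities persist when the $j_c$ are sorted increasingly. Hence the matrix is triangular if partitions are ordered first by length and then by partial sums.

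For $J=I$ only $\prod t_c^{2r_c}$ survives. The fiber of $Z_{l_c}\to Z_{l_{c-1}}$ is $(S^2)^{2r_c}$. So the diagonal entry is $\pm2^{2Ni}\prod(2r_c)!$, which is a unit. $\square$

*Proof of Theorem D.* Let $p$ be a prime dividing $o_k$. We saw that $p-1\nmid2k$, so $p\neq3$. Also $p\ne5$, since $5\nmid2^{2k-1}-1$, and Kummer's congruence gives $B_{2k}/2k\equiv B_2/2\not\equiv0\pmod5$ for odd $k$. Thus $p\ge7$.

We show that $\operatorname{sgn}_p$ is nonzero on $\mathcal P_{4k-1}\cap bP_{4k}$. Once this is known for all $p$, that subgroup of the cyclic group $bP_{4k}$ has index a power of 2, which is the theorem.

Put $\nu=(p-1)/2$, and write $k=q\nu+\mu$ with $0\le\mu<\nu$. Let $R$ be the $\mathbb Z_{(p)}$-span of the polynomials $\Phi$ of all towers with $n+i=k-1$ and $i<\nu$. By Theorem 2.3, Propositions 3.1 and 3.4, and Lemma 4.1, each number $p^q\Lambda(\Phi)$ lies in $\mathbb Z_{(p)}$. Up to a unit, it reduces to $\operatorname{sgn}_p$ of a sphere in $\mathcal P_{4k-1}\cap bP_{4k}$. It therefore suffices to find
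$$(4.3)\qquad\Psi\in R\quad\text{with}\quad p^q\Lambda(\Psi)\ \text{ a unit in }\mathbb Z_{(p)} .$$

Expanding (3.2) gives
$$\begin{aligned}\varphi_1&=a-\tau-\tfrac23,\\ \varphi_2&=\tfrac12(a^2-\tau^2)-\tfrac23(a-\tau)+\tfrac7{45},\\ \varphi_3&=\tfrac13(a^3-\tau^3)-\tfrac23(a^2-\tau^2)+\tfrac{17}{45}(a-\tau)-\tfrac{124}{2835}.\end{aligned}$$
Set $b=a-\varphi_1=\tau+\frac23$.

*Case 1: $q\ge1$.* Take $\Psi=a^{q\nu-1}b^\mu$. It is an integral combination of the products $a^{k-1-i}\varphi_1^i$ with $i\le\mu$. Since $k-1-i\ge\nu-1\ge\max(\mu,2)$, Lemma 4.2 shows that $\Psi\in R$. The number $\Lambda(\Psi)$ is the coefficient of $\tau^{q\nu}$ in $(\tau+\frac23)^\mu\lambda(\tau)$.

Substitute $\tau=\varpi t$, where $\varpi^\nu=p$. The $p$-adic valuation of $\varpi^j/(2j+1)$ is $j/\nu-v_p(2j+1)$. If $v_p(2j+1)=v$, then $j/\nu\ge(p^v-1)/(p-1)\geq v$. So the valuation is zero for $j=0$ and $j=\nu$, and positive otherwise. Hence $(\tau+\frac23)^\mu\lambda(\tau)$ becomes a power series in $t$ over $\mathbb Z_{(p)}[\varpi]$, congruent to $(\frac23)^\mu/(1+t^\nu)$ modulo $\varpi$. Its coefficient of $t^{q\nu}$ is $p^q\Lambda(\Psi)$, which is therefore a unit.

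*Case 2: $q=0$ and $k\ge7$.* Here $p\ge17$. Give $a,\varphi_1,\varphi_2,\varphi_3$ the weights $1,1,2,3$, and let $M_j$ be the $\mathbb Z_{(p)}$-span of their monomials of weight $j$. Then
$$c:=\tfrac34\big(\varphi_2-\tfrac12a^2+ab+\tfrac12b^2\big)=\tau+\tfrac{31}{30}$$
lies in $M_2$, and $M_3$ contains
$$\begin{aligned}31ab^2-\tfrac{40}3ac&=31\tau+28,\\ \varphi_3+\tfrac13(b^3-a^3)+a^2b-\tfrac43(a+b)c&=-\tfrac1{315}(693\tau+692).\end{aligned}$$
Since $31\cdot692-28\cdot693=2^{11}$, the module $M_3$ contains 1 and $\tau$. It also contains $bc$ and $b^3$, and hence all polynomials in $\tau$ of degree at most 3. Multiplying by $a$ and $b$, we see inductively that $M_j$ contains all polynomials of degree at most $j$, for every $j\ge3$.

Take $j=\lfloor(k-1)/2\rfloor$. By Lemma 4.2, $a^{k-1-j}M_j\subset R$. Since $\tau^{k-2-j}\in M_j$, we get $a\in R$. Finally $\Lambda(a)=56/45$ is a unit.

*Case 3: $q=0$ and $3\le k\le6$.* The following elements lie in $R$ by Lemma 4.2, and satisfy (4.3).

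| $k$ | $o_k$ | primes with $q=0$ | $\Psi$ | $\Lambda(\Psi)$ |
|---|---|---|---|---|
| 3 | $31$ | $31$ | $a^2$ | $-2^2\cdot61/189$ |
| 4 | $127$ | $127$ | $a^3$ | $2^4\cdot1117/14175$ |
| 5 | $7\cdot73$ | $73$ | $a^2b^2$ | $-2^2\cdot17\cdot31/8505$ |
| 6 | $23\cdot89\cdot691$ | $23,\ 89,\ 691$ | $a^3b^2$ | $2^3\cdot11^3/127575$ |

This proves Theorem D, and with it Theorem A and Corollary B. $\square$

## 5. Remarks and open questions

The formula of Proposition 3.4 can be tested on the case $n=1$, which we excluded. A twist is then linear on each Hopf fiber, so one expects the standard sphere. Indeed, for $k=2$ and $k=3$ the relevant numbers are $\Lambda(a)=56/45$ and $\Lambda(a\varphi_1)=-248/315$. Their numerators are divisible by $o_2=7$ and $o_3=31$ respectively.

Our proof breaks down at the prime 2 in Lemmas 4.1 and 4.2. For odd $p$, the power $p^q$ spent on constructing the twist is recovered exactly by the denominator of $\Lambda(\Psi)$. We have no such balance at 2, where some nontrivial elements are obtained in [DHZ], [CDZ] and [GG2]. By Theorems C and D, the conjecture of the introduction would follow in dimension $4k-1$ from a positive answer to the next question.

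**Problem 5.1.** *For $k\ge3$, does $\mathcal P_{4k-1}$ contain an odd multiple of the generator of $bP_{4k}$?*

The other dimensions in which the conjecture has content are those of the exotic Kervaire spheres. Positive curvature is known in dimension 9 (see [CDNZ], [HLY2]).

**Problem 5.2.** *Does $\mathcal P_{4k+1}$ contain the Kervaire sphere for every $k$?*
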